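\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage[all]{xy}

\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\newenvironment{proof}{{\bf Proof:}}{$\text{ }\blacksquare$}

\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\JJ}{\mathcal J}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Sing}{\operatorname{Sing}}

\begin{document}

\title{Derived cobordism and Kuranishi models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent A transversality theorem is proved for derived algebraic cobordism. It implies that the cobordism ring of a smooth quasi-projective variety over any field is generated, as an abelian group, by smooth varieties. Earlier proofs of this used resolution of singularities in characteristic $0$, and inverted $p$ in characteristic $p$. The same method applies in mixed characteristic, and shows that the cobordism ring of any quasi-projective scheme vanishes above its dimension. An example shows that transversality to inseparable maps cannot be achieved.
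\end{abstract}

\section{Introduction}

Consider a vector bundle over a compact $C^\infty$-manifold, with its zero section and one more section:
$$\xymatrix{M\ar@<+.5ex>[r]^0\ar@<-.5ex>[r]_\sigma & F.}$$
The locus where the two agree can be very singular. After a small perturbation of $\sigma$ it becomes a manifold, whose cobordism class does not depend on the perturbation.

The triple $(M,F,\sigma)$ is a Kuranishi model. Spivak showed that every compact derived manifold is the zero locus of a section, and deduced that it is cobordant to a manifold (\cite{Sp10}). Borisov compared such derived zero loci with their linearised versions, and found that linearising loses morphisms, but does not change the equivalence classes of objects (\cite{Bo12}). Below, too, a question about objects is answered on a linear model.\footnote{No theorem of $C^\infty$-geometry is used below.}

\smallskip

In algebraic geometry derived manifolds are replaced by quasi-smooth derived schemes. Here a section may have no perturbations at all, and the known analogues of Spivak's theorem rest on desingularization. In characteristic $0$ Lowrey and Sch\"urg used resolution of singularities to identify derived bordism with the theory of Levine and Morel (\cite{LS16},\cite{LM07}). Over a field of characteristic $p$, and over suitable discrete valuation rings, Annala used alterations to show that derived bordism is generated by regular schemes {\it after inverting $p$} (\cite{An23b}). This leaves the integral problem: is a quasi-smooth projective scheme in characteristic $p$ cobordant to an integer combination of smooth projective varieties? In particular, is it cobordant to zero if its virtual dimension is negative?

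We show that the answer is yes, over every field, and also relative to any smooth quasi-projective variety $X$. More generally, $X$ can be singular, and then the cobordism ring of $X$ is generated by cycles that are transverse to any given smooth strata. There is a version in mixed characteristic. Neither resolution of singularities nor alterations are used.

\smallskip

The idea is as follows. Embed a quasi-smooth $V$ into a smooth variety, with virtual codimension $c$, and let $B$ be the derived blow-up along $V$, with exceptional divisor $E$. Up to correction terms, $V$ is cobordant to the zero locus in a Kuranishi model on $B$, with the bundle $\OO(E)\oplus\OO(-E)^{\oplus c-1}$. This bundle is split, so the formal group law trades it for very ample line bundles, whose sections can be perturbed. Of course $B$ is singular. But if the singular locus of $V$ has dimension $s$, that of $B$ has dimension at most $s+c-1$, and we cut $B$ at least $c$ times. So we gain one dimension, and we can repeat.

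Writing a subvariety as the image of a self-intersection of the exceptional divisor is a classical device for smoothing cycles (\cite{Hi68},\cite{KV24}). There it is applied after the subvariety has been resolved. The use of derived blow-ups to compute in cobordism is due to Annala (\cite{An23a},\cite{An23b}). What we add is the dimension count for a singular centre, and the induction based on it.

\smallskip

Two things are not proved here. We find generators, and do not determine the relations between them. Also, for a singular $X$ we treat the cobordism ring, where the {\it morphisms} $V\rightarrow X$ are quasi-smooth, and not the bordism group, where the {\it schemes} $V$ are. The two notions of cycle agree for smooth $X$.\footnote{If the bordism group of a singular local complete intersection variety were generated by smooth varieties, this variety would have a smooth alteration of degree prime to $p$.}

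\medskip

The paper is arranged as follows. Section \ref{Cycles} recalls the cobordism ring and Euler classes. Section \ref{Filtration} introduces a filtration, which counts how many times a class allows us to cut by a divisor. In section \ref{Models} we replace a cycle with a split Kuranishi model, and locate the correction terms in this filtration.

Section \ref{Defects} lists the three properties of the dimension of the singular locus that we need, and checks them in three situations. The induction is carried out in section \ref{Lowering}. The main theorem, its consequences and the example are in section \ref{Smooth}.

\tableofcontents

\section{Derived cobordism}

\subsection{Cycles and Euler classes}\label{Cycles}

We fix a Noetherian ring $A$ of finite Krull dimension. All derived schemes are quasi-projective over $A$, and all fibre products and zero loci are derived. By $\dim$ we mean the Krull dimension of the underlying space, with $\dim\emptyset=-\infty$. For a vector bundle $F$ we write $\PP(F)$ for the bundle of its rank $1$ quotients, and $\OO(1)$ for the universal quotient.

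The letters $G,G',G_1,\ldots$ always denote smooth projective $A$-schemes of constant relative dimension. As in the classical case, the Picard group of a quasi-projective derived scheme is generated by very ample bundles, and every vector bundle has a globally generated twist (\cite{An22}). Hence every vector bundle is pulled back from some $G$, namely from the product of a Grassmannian and a projective space.

\smallskip

A morphism $V\rightarrow X$ is \underline{quasi-smooth} if locally $V$ is the zero locus of $m$ functions on $X\times\mathbb A^n$. The number $m-n$ is its \underline{codimension}. \underline{A virtual Cartier divisor} is the zero locus of a section of a line bundle. The sum of two such divisors is the zero locus of the product of the sections.

\begin{definition} (\cite{An21},\cite{AY23}) \underline{A cycle over $X$} is a projective quasi-smooth morphism $V\rightarrow X$ of constant codimension. The group $\Omega^i(X)$ is generated by the equivalence classes of cycles of codimension $i$, with disjoint union as the sum, modulo the \underline{double point relations}
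\begin{equation}\label{DoublePoint}[W_0]=[D_1]+[D_2]-[\PP_{D_1\cap D_2}(\OO(D_1)\oplus\OO)].\end{equation}
Here $W$ is a cycle over $X\times\PP^1$, its fibre over $0$ is $W_0$, and its fibre over $\infty$ is the sum of virtual Cartier divisors $D_1,D_2$ on $W$.\end{definition}

This is the derived form of the relation of Levine and Pandharipande (\cite{LP09}).\footnote{In \cite{An21} $\Omega^*(X)$ is called the universal precobordism ring. The derived cobordism ring used in \cite{An23b} is a quotient of it, so our results on generators and on vanishing hold for that ring as well.} We use the following facts from \cite{An21},\cite{AY23}.
\begin{itemize}
\item[1.] Fibre product makes $\Omega^*(X)$ a commutative graded ring. There are pullbacks along all morphisms and pushforwards along cycles. They satisfy base change and the projection formula.
\item[2.] For a vector bundle $F$ on $X$, the class of the zero locus of a section of $F$ does not depend on the section. It is \underline{the Euler class} $e(F)$.
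\item[3.] Euler classes of line bundles are nilpotent. There is a formal group law $\sum a_{ij}x^iy^j$ over $\Omega^*(\Spec A)$, s.t.
\begin{equation}\label{FGL}e(L\otimes M)=\sum a_{ij}\,e(L)^ie(M)^j\end{equation}
for all line bundles $L,M$.
\end{itemize}
Let $\Lambda\subseteq\Omega^*(\Spec A)$ be the subring spanned by smooth projective $A$-schemes. The next lemma is standard.

\begin{lemma}\label{Coefficients}\begin{itemize}
\item[1.] All $a_{ij}$ lie in $\Lambda$.
\item[2.] If $f\in R[x]$ is monic of degree $m$, then $[\Spec R[x]/f]=m$ in $\Omega^0(\Spec R)$.
\end{itemize}\end{lemma}
\begin{proof} Let $H_{m,n}\subset\PP^m\times\PP^n$ be the smooth Milnor hypersurface of bidegree $(1,1)$. Pushing (\ref{FGL}) forward to $\Spec A$ we get
\begin{equation}[H_{m,n}]=\sum_{i\leq m,\,j\leq n}a_{ij}[\PP^{m-i}][\PP^{n-j}].\end{equation}
The coefficient of $a_{mn}$ is $1$, so the first claim follows by induction. For the second, $\Spec R[x]/f$ is the zero locus of a section of $\OO(m)$ on $\PP^1_R$. Since $e(\OO(1))^2=0$, we have $e(\OO(m))=m\,e(\OO(1))$.\end{proof}

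\subsection{A filtration by Euler classes}\label{Filtration}

\begin{definition} Let $V$ be a derived scheme. \underline{A universal class} on $V$ is an integer combination of classes
\begin{equation}\label{Universal}g^*p_*(e(M_1)\cdots e(M_t)),\qquad t\geq 0,\end{equation}
where $g:V\rightarrow G_1$ is any morphism, $p:G_1'\rightarrow G_1$ is smooth, and $M_1,\ldots,M_t$ are line bundles on $G_1'$. The group of universal classes is denoted by $\CC(V)$.\end{definition}

Taking products of the schemes $G_1$ we see that $\CC(V)$ is a subring of $\Omega^*(V)$. It is stable under pullbacks, and it contains $\Lambda$ and the Euler classes of all line bundles.

Let $F$ be a vector bundle on $V$, let $q:\PP(F)\rightarrow V$ be the projection, and let $\xi:=e(\OO(1))$. Since $F$ is pulled back from some $G_1$, the classes $q_*(\xi^i)$ are universal. So is the class of $\PP_{\PP(F)}(\OO(-1)\oplus\OO)\rightarrow V$.

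\begin{definition} For $r\geq 0$ the group $\JJ^r(V)\subseteq\Omega^*(V)$ of \underline{classes of order $r$} is generated by the classes
\begin{equation}\label{Order}p_*(\gamma\cdot e(M_1)\cdots e(M_{d+r})),\end{equation}
where $p:P\rightarrow V$ is smooth and projective of relative dimension $d$, $\gamma\in\CC(P)$, and the $M_j$ are line bundles on $P$.\end{definition}

The groups $\JJ^r$ are stable under pullbacks. For $p:P\rightarrow V$ as in the definition we have
\begin{equation}\label{Rules}\CC(V)\subseteq\JJ^0(V),\quad\JJ^r(V)\cdot\JJ^{r'}(V)\subseteq\JJ^{r+r'}(V),\quad p_*\JJ^{r+d}(P)\subseteq\JJ^r(V).\end{equation}
The second inclusion is obtained from fibre products over $V$, and the third from composition.

\subsection{Split Kuranishi models}\label{Models}

We recall the properties of derived blow-ups from \cite{KR18}. Let $V\rightarrow Y$ be a quasi-smooth closed immersion of codimension $c\geq 1$, with normal bundle $\mathcal N$.
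\begin{itemize}
\item[1.] The derived blow-up $\pi:B=\Bl_VY\rightarrow Y$ is a cycle of codimension $0$, and it is an isomorphism over $Y\setminus V$.
\item[2.] It commutes with all base changes. If $V$ and $Y$ are classical, it is the usual blow-up.
\item[3.] There is a virtual Cartier divisor $E=\PP(\mathcal N^\vee)$ on $B$, lying over $V$, whose underlying space is $\pi^{-1}(V)$. One has $\OO(-E)|_E=\OO(1)$.
\end{itemize}
For a vector bundle $F$ of rank $c\geq 1$ on $V$ we put
\begin{equation}\theta(F):=q_*(\xi^{c-1})\in\CC(V).\end{equation}
Writing $j$ for the immersion $V\rightarrow Y$, we obtain from the projection formula that
\begin{equation}\label{Model}j_*\theta(\mathcal N^\vee)=\pi_*\big(e(\OO(E))\cdot e(\OO(-E))^{c-1}\big).\end{equation}
The right hand side is the zero locus in a Kuranishi model on $B$ with a split bundle. In the Chow ring the analogue of $\theta(F)$ is $1$, and the left hand side is the class of $V$. In cobordism there are corrections. We need to know that they have positive order. The proof below is a filtered version of the splitting principle of \cite{An23a}.

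\begin{proposition}\label{Theta} For every vector bundle $F$ of positive rank on $V$ we have $\theta(F)\in 1+\JJ^1(V)$.\end{proposition}
\begin{proof} Twisting $F$ by a line bundle $L$ replaces $\xi$ with its formal sum with $e(L)$. This changes $\theta(F)$ by an element of $e(L)\CC(V)\subseteq\JJ^1(V)$. So we can assume that $F$ is globally generated. For such $F$ we prove, by induction on the rank $c$, that
\begin{equation}\label{Both}\theta(F)\in 1+\JJ^1(V),\qquad e(F)\in\JJ^c(V).\end{equation}
This is clear for $c=1$, so let $c\geq 2$. Both statements are stable under pullbacks, hence we can assume that $V$ is a Grassmannian over $A$.

Let $p:P=\PP(F^\vee)\rightarrow V$ be the bundle of lines in $F$. On $P$ we have an exact sequence
\begin{equation}\label{Tautological}\xymatrix{0\ar[r] & \ell\ar[r] & p^*F\ar[r] & F'\ar[r] & 0.}\end{equation}
The bundle $F'$ is globally generated of rank $c-1$, so (\ref{Both}) holds for it. Put
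\begin{equation}w:=p_*e(F').\end{equation}
By (\ref{Rules}) we have $w\in\JJ^0(V)$. We claim that $w$ is invertible in the ring $\JJ^0(V)$.

Let $z:V\rightarrow Y:=\Tot(F)$ be the zero section, and let $W$ be the blow-up of $Y\times\PP^1$ along $V\times\infty$. Its fibre over $0$ is $Y$. Its fibre over $\infty$ is the sum of $\PP(F^\vee\oplus\OO)$ and $\Bl_VY$, which meet in $P$. So (\ref{DoublePoint}) gives, in $\Omega^0(Y)$,
\begin{equation}[\Bl_VY]=1+z_*\beta,\qquad\beta:=[\PP_P(\ell\oplus\OO)]-[\PP(F^\vee\oplus\OO)]\in\CC(V).\end{equation}
Now $\Bl_VY\subset Y\times_VP$ is the zero locus of the tautological section of $F'$. Therefore, pulling back along $z$, we obtain
\begin{equation}w=1+e(F)\beta.\end{equation}
If $F$ is generated by $N$ sections, then $F^{\oplus N}$ has a nowhere vanishing section, and $e(F)^N=0$. Thus $1-w$ is a nilpotent element of $\JJ^0(V)$, and the claim follows.

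Next we compute the two classes in (\ref{Both}) on $P$. Inside $\Tot(p^*F)$ the subbundle $\Tot(\ell)$ is the zero locus of a section of $F'$, and inside $\Tot(\ell)$ the zero section is the zero locus of a section of $\ell$. Hence $e(p^*F)=e(\ell)e(F')\in\JJ^c(P)$, and
\begin{equation}e(F)\cdot w=p_*\big(e(p^*F)e(F')\big)\in p_*\JJ^{2c-1}(P)\subseteq\JJ^c(V).\end{equation}
The divisor $\PP(F')\subset\PP(p^*F)$ is the zero locus of a section of $\OO(1)\otimes\ell^{-1}$. So (\ref{FGL}) shows that $\theta(F')-\theta(p^*F)\in e(\ell^{-1})\CC(P)$. Therefore $\theta(p^*F)-1\in\JJ^1(P)$, and
\begin{equation}(\theta(F)-1)\cdot w=p_*\big((\theta(p^*F)-1)e(F')\big)\in p_*\JJ^c(P)\subseteq\JJ^1(V).\end{equation}
Multiplying by $w^{-1}\in\JJ^0(V)$ we obtain (\ref{Both}).\end{proof}

\section{Transversality}

\subsection{Defects}\label{Defects}

From now on we fix a derived scheme $X$. Every cycle over $X\times G$ is also a cycle over $X$. Conversely, since $G$ is smooth, a cycle $V$ over $X$ together with any morphism $V\rightarrow G$ is a cycle over $X\times G$.

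\begin{definition} \underline{A defect} is a function $\delta$ on equivalence classes of cycles over $X$, with values in $\{-\infty,0,1,2,\ldots\}$, s.t. for every cycle $V$ the following hold.
\begin{itemize}
\item[D1.] If $P\rightarrow V$ is smooth and projective of relative dimension $d$, then $\delta(P)\leq\delta(V)+d$.
\item[D2.] The group ${\rm Pic}(V)$ is generated by line bundles $H$, s.t. $e(H)\in\Omega^1(V)$ is an integer combination of cycles $D\rightarrow V$ with $\dim D<\dim V$ and $\delta(D)\leq\delta(V)-1$.
\item[D3.] If $V\rightarrow X\times G$ is a closed immersion over $X$ of codimension $c\geq 1$, then $\delta(\Bl_V(X\times G))\leq\delta(V)+c-1$.
\end{itemize}
A cycle $V$ is \underline{transverse} if $\delta(V)=-\infty$.\end{definition}

Notice that if $\delta(V)\leq 0$, the cycles $D$ in D2 are transverse.

Our main example measures singularities. For a derived scheme $Z$ over a field, let $\Sing Z$ be the closed subset where $Z$ is not smooth.\footnote{Smooth derived schemes over a field are classical. So $\Sing Z$ contains every point where $Z$ has a non-trivial derived structure.}

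\begin{proposition}\label{FieldDefect} Let $A=k$ be a field. Let $T_1,\ldots,T_m$ be smooth $k$-schemes, with locally closed immersions $T_j\rightarrow X$. Then
\begin{equation}\delta(V):=\max_j\,\dim\Sing(V\times_XT_j)\end{equation}
is a defect.\end{proposition}
\begin{proof} We write $V_j:=V\times_XT_j$. In the situation of D1 the set $\Sing P_j$ is the pre-image of $\Sing V_j$, which proves D1.

For D2 let $H$ be very ample, giving an immersion $V\rightarrow\PP^M$. Each $V_j\setminus\Sing V_j$ is then a smooth locally closed subscheme of $\PP^M$. By the Bertini theorem there is a non-empty open set of hyperplanes that meet all of these subschemes transversally, and contain no irreducible component of $V$ or of any $\Sing V_j$. If $k$ is infinite, this open set has a rational point, and the corresponding hyperplane section $D$ is as required.

If $k$ is finite, the open set has points over two extensions $k_1,k_2$ of coprime degrees. They give divisors $D_\nu\subset V\otimes_kk_\nu$, which we regard as cycles over $V$. They satisfy the two inequalities in D2. By Lemma \ref{Coefficients} we have $[D_\nu]=[k_\nu:k]\,e(H)$. So $e(H)$ is an integer combination of $[D_1]$ and $[D_2]$.

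For D3 let $B=\Bl_V(X\times G)$. By base change $B_j$ is the derived blow-up of the smooth scheme $T_j\times G$ along $V_j$. Away from $\Sing V_j$ it is the usual blow-up along a smooth centre, so it is smooth. The pre-image of $\Sing V_j$ is a $\PP^{c-1}$-bundle over $\Sing V_j$. This proves D3.\end{proof}

\smallskip

In mixed characteristic we replace smoothness by regularity. A derived scheme is \underline{regular} at a point, if its local ring there is discrete and regular.

\begin{proposition}\label{MixedDefect} Let $A$ be a discrete valuation ring with perfect residue field $\kappa$, and with fraction field $K$ of characteristic $0$. Suppose that $X$ is regular. Then the dimension of the non-regular locus of $V$ is a defect.\end{proposition}
\begin{proof} The ring $A$ is excellent, and a cycle over $X$ has only finitely many non-zero homotopy sheaves. So the regular locus $U\subseteq V$ is open. D1 and D3 are proved as before, since the blow-up of a regular scheme along a regular centre is regular.

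For D2 choose an immersion $V\rightarrow\PP^M_A$. The generic fibre $U_K$ is smooth. Stratify the reduced special fibre of $U$ into finitely many smooth $\kappa$-schemes. We look for a linear form $h$ over $A$, s.t.
\begin{itemize}
\item $h=0$ is transverse to $U_K$, and its reduction is transverse to all the strata,
\item $h$ does not vanish at the generic points of $V$ and of $V\setminus U$.
\end{itemize}
Then at each point $x\in U$ where $h$ vanishes we have $h\notin\mathfrak m_x^2$, since this holds already on $U_K$ or on the stratum through $x$. Hence the zero locus of $h$ is regular along $U$, and it satisfies D2.

The requirements define a non-empty open set of forms over $\kappa$, and a non-empty open set of forms over $K$. The lifts to $A$ of a given form over $\kappa$ are Zariski dense in $K^{M+1}$. So $h$ exists if $\kappa$ is infinite. If $\kappa$ is finite, it exists over two finite unramified extensions $A[x]/f$ of coprime degrees, and we use Lemma \ref{Coefficients} as before.\end{proof}

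\smallskip

The last example needs no assumptions on $A$ and $X$.

\begin{proposition}\label{DimensionDefect} For a cycle $V$ of codimension $i$ put $\delta(V):=-\infty$ if $\dim V\leq\dim X-i$, and $\delta(V):=\dim V$ otherwise. Then $\delta$ is a defect.\end{proposition}
\begin{proof} In D1 the codimension drops by $d$, and the dimension grows by at most $d$.

For D2 let $H$ be very ample, giving $V\rightarrow\PP^M_A$, and let $\eta_1,\ldots,\eta_m$ be the generic points of $V$. None of them lies in the closure of another. So for each $j$ there is a form $f_j$ that vanishes at $\eta_l$ exactly when $l\neq j$. Choose also a homogeneous coordinate $x_j$ that does not vanish at $\eta_j$. For all large $d$ the section $\sum_jx_j^{d-\deg f_j}f_j$ of $H^d$ vanishes at none of the $\eta_j$. Its zero locus has smaller dimension than $V$, and has codimension $i+1$ over $X$. Since $H=H^{d+1}\otimes H^{-d}$, this proves D2.

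For D3 let $G$ have relative dimension $n$, so that $i=c-n$, and the blow-up $B$ has codimension $-n$ over $X$. An irreducible component of $B$ either lies in the exceptional divisor, or is birational to a component of $X\times G$. Hence
\begin{equation}\dim B\leq\max(\dim X+n,\;\dim V+c-1).\end{equation}
If the maximum is $\dim X+n$, then $B$ is transverse. Otherwise $\dim V>\dim X-i$, and $\delta(B)\leq\dim V+c-1=\delta(V)+c-1$.\end{proof}

\subsection{Lowering the defect}\label{Lowering}

Fix a defect $\delta$. For each $G$ let $\Omega_\delta(X\times G)\subseteq\Omega^*(X\times G)$ be the subgroup generated by the cycles that are transverse as cycles over $X$. We would like to show that this is the whole group. Allowing the factor $G$ lets us carry vector bundles through the induction.

We will use the following consequence of (\ref{FGL}) and D2. If $M$ is a line bundle on a cycle $V$, then
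\begin{equation}\label{Expansion}e(M)=\sum_je(H_j)\gamma_j,\end{equation}
where the $H_j$ are as in D2, and the $\gamma_j$ are polynomials in Euler classes of line bundles, with coefficients in $\Lambda$. Indeed, $M$ is a product of bundles $H_j^{\pm 1}$, the formal sum and the formal inverse have no constant terms, and the series terminate by nilpotence.

\begin{lemma}\label{Stability} The groups $\Omega_\delta$ are preserved by
\begin{itemize}
\item[1.] pushforward and pullback along $X\times G'\rightarrow X\times G$, for smooth $G'\rightarrow G$,
\item[2.] multiplication by elements of $\Lambda$ and by Euler classes of line bundles.
\end{itemize}\end{lemma}
\begin{proof} Pushforward does not change the underlying cycle over $X$. Pullback and multiplication by $\Lambda$ preserve transversality by D1.

Let $f:V\rightarrow X\times G$ be transverse. We show, by induction on $\dim V$, that $f_*(a\cdot e(M_1)\cdots e(M_t))\in\Omega_\delta$ for all $a\in\Lambda$ and all line bundles $M_j$ on $V$. We have just seen this for $t=0$. For $t>0$ apply (\ref{Expansion}) to $M_t$, and use D2 and the projection formula. We get a combination of classes of the same form, coming from transverse cycles $D$ with $\dim D<\dim V$.\end{proof}

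\begin{lemma}\label{Cutting} Let $s\geq 0$. Suppose that, for all $G$, every cycle over $X\times G$ with defect $<s$ has its class in $\Omega_\delta(X\times G)$. Then for every cycle $f:V\rightarrow X\times G$ and every $r\geq 0$
\begin{equation}\delta(V)<s+r\quad\Longrightarrow\quad f_*\JJ^r(V)\subseteq\Omega_\delta(X\times G).\end{equation}\end{lemma}
\begin{proof} Consider a generator (\ref{Order}). By D1 we have $\delta(P)<s+r+d$. So it is enough to prove the following: if $f:P\rightarrow X\times G$ is a cycle with $\delta(P)<s+t$, then
\begin{equation}\label{Claim}f_*(\gamma\cdot e(M_1)\cdots e(M_t))\in\Omega_\delta(X\times G)\end{equation}
for all $\gamma\in\CC(P)$ and all line bundles $M_j$ on $P$. We use induction on $t$.

Let $t=0$. We can assume that $\gamma$ has the form (\ref{Universal}), for some $g:P\rightarrow G_1$, some smooth $G_1'\rightarrow G_1$, and some line bundles on $G_1'$. The morphism $(f,g)$ is a cycle over $X\times G\times G_1$ of defect $<s$. So its class lies in $\Omega_\delta(X\times G\times G_1)$. Pull this class back to $X\times G\times G_1'$, multiply by the Euler classes of the given line bundles, and push forward to $X\times G$. By base change the result is $f_*\gamma$. By Lemma \ref{Stability} it lies in $\Omega_\delta(X\times G)$.

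Let $t>0$. Apply (\ref{Expansion}) to $M_t$, and absorb $\gamma_j\in\CC(P)$ into $\gamma$. By D2 and the projection formula, the class in (\ref{Claim}) becomes a combination of classes of the same form with $t-1$ Euler factors, coming from cycles $D$ with $\delta(D)<s+t-1$. These lie in $\Omega_\delta(X\times G)$ by induction.\end{proof}

\smallskip

We can now carry out the argument outlined in the introduction.

\begin{proposition}\label{Generation} For every defect $\delta$ and every $G$ we have
\begin{equation}\Omega_\delta(X\times G)=\Omega^*(X\times G).\end{equation}\end{proposition}
\begin{proof} We show, by induction on $s\geq 0$, that for all $G$ every cycle of defect $<s$ has its class in $\Omega_\delta(X\times G)$. For $s=0$ such a cycle is transverse. Suppose that the statement holds for $s$, so that Lemma \ref{Cutting} applies, and let $f:V\rightarrow X\times G$ be a cycle with $\delta(V)=s$.

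Factor $f$ through a closed immersion $V\rightarrow X\times G\times\PP^N$. It is quasi-smooth, and by increasing $N$ we can assume that its codimension $c$ is positive. Let $\mathcal N$ be its normal bundle, let $B$ be the derived blow-up along it, and let $b:B\rightarrow X\times G$ be the projection. By (\ref{Model}) we have
\begin{equation}\label{Final}[V]=b_*\big(e(\OO(E))\cdot e(\OO(-E))^{c-1}\big)-f_*\big(\theta(\mathcal N^\vee)-1\big).\end{equation}
The first term lies in $b_*\JJ^c(B)$, and D3 gives $\delta(B)\leq s+c-1<s+c$. The second term lies in $f_*\JJ^1(V)$ by Proposition \ref{Theta}, and $\delta(V)<s+1$. By Lemma \ref{Cutting} both terms belong to $\Omega_\delta(X\times G)$.\end{proof}

\subsection{Smooth cycles}\label{Smooth}

Applying Proposition \ref{Generation}, with $G=\Spec A$, to the defects from Propositions \ref{FieldDefect}, \ref{MixedDefect}, \ref{DimensionDefect}, we obtain the main result.

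\begin{theorem}\label{Main} Let $X$ be a quasi-projective derived scheme over a Noetherian ring $A$ of finite Krull dimension.
\begin{itemize}
\item[1.] Let $A=k$ be any field, and let $T_1,\ldots,T_m\rightarrow X$ be locally closed immersions of smooth $k$-schemes. Then $\Omega^*(X)$ is generated, as an abelian group, by cycles $V\rightarrow X$, s.t. every $V\times_XT_j$ is smooth over $k$.

In particular, if $X$ is smooth, $\Omega^*(X)$ is generated by projective morphisms from smooth varieties.
\item[2.] Let $A$ be a discrete valuation ring with perfect residue field and with fraction field of characteristic $0$, and let $X$ be regular. Then $\Omega^*(X)$ is generated by projective morphisms from regular schemes.
\item[3.] For any $A$ and $X$, the group $\Omega^i(X)$ is generated by cycles $V$ with $\dim V\leq\dim X-i$. In particular $\Omega^i(X)=0$ for $i>\dim X$.
\end{itemize}\end{theorem}

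Taking $X=\Spec k$ answers both questions from the introduction. We record three further consequences. The first says that derived schemes are not needed as generators, even when $X$ is singular.

\begin{corollary} Let $X$ be a classical quasi-projective scheme over a perfect field. Then $\Omega^*(X)$ is generated by projective local complete intersection morphisms from classical schemes.\end{corollary}
\begin{proof} By generic flatness and Noetherian induction, we can stratify $X$ into smooth locally closed subschemes $T_j$, along which $X$ is normally flat. It is enough to show that a cycle $V$ is classical, if all $V\times_XT_j$ are smooth.

Embed $V$ into $X\times\PP^N$, and take a point of $V$ lying over $T_j$. Let $R$ be the local ring of $X\times\PP^N$ at this point, and let $I\subset R$ be the ideal of $T_j\times\PP^N$. The local ring of $V$ is a Koszul complex $K$ over $R$. Since $V\times_XT_j$ is classical, $K\otimes R/I$ has no higher homology. Each $I^n/I^{n+1}$ is flat over $R/I$, so the same is true for $K\otimes R/I^n$. Passing to the limit, it is true over the $I$-adic completion of $R$. This completion is faithfully flat over $R$, hence $K$ has no higher homology.\end{proof}

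\smallskip

Now let $X$ be smooth over a field. A cycle $f:V\rightarrow X$ has a virtual fundamental class $[V]^{vir}$ (\cite{BF97}), which is the usual one if $V$ is classical. The assignment $V\mapsto f_*[V]^{vir}$ defines a homomorphism
\begin{equation}\label{Chow}\xymatrix{\Omega^*(X)\ar[r] & CH^*(X).}\end{equation}
Indeed, in (\ref{DoublePoint}) the virtual class of a divisor is obtained by applying $c_1$ of its line bundle to $[W]^{vir}$, and the $\PP^1$-bundle pushes forward to $0$.

\begin{corollary} Let $X$ be smooth and quasi-projective over any field. The class of a local complete intersection subvariety of $X$, and more generally $f_*[V]^{vir}$ for any cycle $f:V\rightarrow X$, is an integer combination of pushforwards of smooth varieties that are projective over $X$.\end{corollary}
\begin{proof} Apply (\ref{Chow}) to part 1 of Theorem \ref{Main}.\end{proof}

\begin{corollary}\label{ZeroCycles} Let $X$ be smooth and quasi-projective of pure dimension $d$ over any field. Then (\ref{Chow}) gives an isomorphism $\Omega^d(X)\cong CH_0(X)$.\end{corollary}
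\begin{proof} Each closed point of $X$ is a cycle. If $\kappa'$ is a finite extension of the residue field $\kappa(x)$, then $[\Spec\kappa']=[\kappa':\kappa(x)]\,[x]$ in $\Omega^d(X)$. This follows from Lemma \ref{Coefficients}, applied to a tower of simple extensions. So by Theorem \ref{Main} the closed points generate $\Omega^d(X)$. It remains to show that rational equivalences hold in $\Omega^d(X)$.

Let $C\rightarrow X$ be the normalization of an integral curve in $X$. It is a cycle, since $C$ and $X$ are regular. Let $\sum n_xx$ be a principal divisor on $C$. By Theorem \ref{Main} products of two Euler classes vanish on $C$, so (\ref{FGL}) gives
\begin{equation}0=e\Big(\OO\Big(\sum n_xx\Big)\Big)=\sum n_x[x]\in\Omega^1(C).\end{equation}
Pushing this forward to $X$ we obtain the required relation.\end{proof}

\smallskip

The assumption in Theorem \ref{Main} that the maps $T_j\rightarrow X$ are immersions cannot be omitted, as the following example shows. Let $k=\mathbb F_p$, let $X=T=\PP^1$, and let $T\rightarrow X$ be the Frobenius morphism. Suppose that $V\rightarrow X$ is a cycle of codimension $1$, s.t. $V\times_XT$ is smooth. Then $V\times_XT$ is classical, reduced and of dimension at most $0$. It is finite and faithfully flat over $V$, so $V$ is a disjoint union of spectra of finite fields. Over each of these the fibre of the Frobenius morphism has the form $\Spec\mathbb F_q[t]/(t-a)^p$, which is not reduced. Hence $V$ is empty. On the other hand, by Corollary \ref{ZeroCycles} we have $\Omega^1(\PP^1)\cong\mathbb Z$.

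\end{document}
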